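\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\PH}{\mathcal P^r}
\newcommand{\Q}{\mathsf Q}

\title{Trapping regions and robust mixing in the $C^r$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $2\le r\le\infty$, a partially hyperbolic diffeomorphism with oriented one-dimensional center can be $C^r$ approximated by one which has a trapping region or is robustly topologically mixing. Neither dynamical coherence nor an invariant volume is assumed.
\end{abstract}

\maketitle

\section{Introduction}

One aim of generic dynamics is to decide when a system consists of a single piece, and whether it still does after perturbation. The obvious obstruction is a \emph{trapping region}: an open set $U\ne\emptyset,M$ with $f(\overline U)\subset U$. Bonatti and Crovisier \cite{BC} proved that a $C^1$ generic diffeomorphism without trapping region is transitive. Crovisier and Potrie \cite{CP} recently obtained robust transitivity for partially hyperbolic diffeomorphisms with one-dimensional center, again in the $C^1$ topology. These results use $C^1$ perturbation lemmas, and they leave the following question.

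\medskip
\noindent{\bf Problem.} {\it For $r\ge2$, can a partially hyperbolic diffeomorphism with one-dimensional center be $C^r$ approximated by one which has a trapping region or is robustly transitive?}
\medskip

We answer it when the center is oriented. Let $M$ be a closed connected manifold. Let $\PH$ be the open set of $C^r$ diffeomorphisms with a partially hyperbolic splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles, such that $\dim E^c=1$ and $Df$ preserves an orientation of $E^c$. We call $f$ \emph{robustly mixing} if every diffeomorphism $C^1$ close to $f$ is topologically mixing.

\begin{thm}\label{t1}
Let $2\le r\le\infty$. There is a $C^1$ open and $C^r$ dense subset of $\PH$ whose elements either have a trapping region or are robustly mixing.
\end{thm}

In particular, for $C^r$ generic $f\in\PH$, chain transitivity, transitivity and robust mixing are equivalent. The orientation is essential to our connecting lemma, and we do not settle the Problem without it.

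The proof uses a geometric property of \emph{laminations}, that is, of non-empty compact invariant unions of strong unstable leaves. A lamination has a \emph{crossing} if two of its leaves cross when projected along the strong stable foliation; see \S2.

\begin{thm}\label{t2}
Let $2\le r\le\infty$. For $C^r$ generic $f\in\PH$, every lamination has a crossing or contains a periodic point with contracting center.
\end{thm}

Let us recall what was known for $r\ge2$. Gan and Shi \cite{GS} proved the closing lemma for one-dimensional center by pushing along $E^c$. Shi and Wang \cite{SW} used the same push to show that chain transitivity generically implies transitivity in the part of $\PH$ which is dynamically coherent and plaque expansive. They do not obtain robustness. Crossings are a form of the $s$-transversality of Avila, Crovisier and Wilkinson \cite{ACW}, who draw strong conclusions from it under the property SH of Pujals and Sambarino \cite{PuS}. Here both properties have to be produced by $C^r$ small perturbations. The closest result to Theorem \ref{t2} is the non-joint integrability theorem of Crovisier, Potrie and Sambarino \cite{CPS}, which is a $C^1$ result.

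Our plan comes from J. Yang's study of Lyapunov stable chain recurrent classes \cite{Y}. Such a class contains the strong unstable leaves of its points. Yang distinguishes cases according to the central dynamics, and in each case finds a leaf of the class which meets the stable manifold of a periodic orbit. This happens directly when the center contracts, and otherwise through a central arc inside the class. We apply this scheme to minimal laminations. They need not be Lyapunov stable, so the central arc has to come from somewhere else: we build it from a crossing.

Three more ideas are borrowed. Entropy is used in \cite{CPS} to find points of a lamination on a common stable leaf. Crossings are used in \cite{ACW} to stack unstable leaves along an expanding center; we do this for a neutral center. The irrational ratio in Lemma \ref{cycle} is the mechanism by which Li and Turaev \cite{LT} create blenders. The main new tool is the counting argument of \S7, which replaces the $C^1$ perturbations of \cite{CPS}.

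In \S3 we prove a connecting lemma, collect the generic properties and state a technical lemma, whose proof is in \S7. In \S4 we study the central derivative along unstable leaves. In \S5 we state the main lemma and deduce both theorems. The main lemma is proved in \S6.

\section{Definitions and notations}

Throughout, $2\le r\le\infty$ and $f\in\PH$. Put $\beta_n(x)=\|Df^n|_{E^c_x}\|$ and $\beta=\beta_1$. We use an adapted metric \cite{Go}: for some $\lambda\in(0,1)$,
\begin{equation}\label{adapted}
\|Df|_{E^s}\|\le\lambda\min\{1,\beta\},\qquad
\|(Df|_{E^u})^{-1}\|^{-1}\ge\lambda^{-1}\max\{1,\beta\}.
\end{equation}
For $v=v^s+v^c+v^u\in T_xM$, let $\|v\|$ be the largest length of the three components, and let $\theta(v)$ be the signed length of $v^c$. We write $A\asymp B$ if $A/B$ stays between two positive constants.

The strong leaves are $W^{ss}(x)$ and $W^{uu}(x)$, and a subscript denotes a closed ball in the leaf. A \emph{$u$-disc} is a ball in a strong unstable leaf. A \emph{central arc} is an arc tangent to $E^c$. Since $f$ is $C^2$, the function $\log\beta$ is H\"older, say with exponent $\alpha\le 1$. This gives \emph{bounded distortion}: $\beta_n(x)\asymp\beta_n(y)$ if $y\in W^{ss}_1(x)$ or $f^ny\in W^{uu}_1(f^nx)$.

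A hyperbolic periodic point $p$ is \emph{contracting} or \emph{expanding} according to its central multiplier. Its full invariant manifolds are $W^s(p)$ and $W^u(p)$. A lamination is \emph{minimal} if it contains no smaller one.

\begin{lem}\label{lam}
\begin{itemize}
\item[a)] For each $u$-disc $D$ there is a minimal lamination $\Lambda$ all of whose $u$-discs are limits of $u$-discs contained in forward iterates of $D$. If $D$ lies in a minimal lamination, then $\Lambda$ is that lamination.
\item[b)] A lamination which meets $W^s(p)$ contains $W^{uu}(p)$.
\item[c)] A lamination carrying an ergodic measure with negative central exponent contains a contracting periodic point.
\end{itemize}
\end{lem}
\begin{proof}
For a), take $x$ in the interior of $D$ and a minimal lamination in the closure of $\bigcup_{y\in\omega(x)}W^{uu}(y)$. Item b) holds because a lamination is closed and invariant. For c), Katok's closing lemma \cite{K} gives contracting periodic points which converge to a point $x$ of the support, and whose stable manifolds have uniform size. Then $W^{uu}(x)$ meets one of these manifolds, and b) applies.
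\end{proof}

Let $\Q_t=\{\max(|x^s|,|x^c|,|x^u|)\le t\}\subset\mathbb R^{\dim E^s}\times\mathbb R\times\mathbb R^{\dim E^u}$. A \emph{box} is a chart onto a neighborhood of $\Q_{10}$ in which the three bundles have slope less than $1/100$ over the corresponding factors, and $x^c$ increases along $E^c$. Let $e$ be the unit vector of the middle factor.

For $p\in\Q_5$, the \emph{plaques} $S(p)\subset W^{ss}(p)$ and $P(p)\subset W^{uu}(p)$ are the graphs through $p$ over $\{|x^s|\le6\}$ and $\{|x^u|\le6\}$. For $p,q\in\Q_5$ the contraction principle gives unique points $A\in S(p)$ and $B\in P(q)$ with $A-B\in\mathbb Re$. Define $\Delta$ by
\[
A-B=\Delta(p,q)\,e .
\]
This number depends only on $S(p)$ and $P(q)$. It is continuous in $(p,q,f)$, and it vanishes exactly when the two plaques meet.

\begin{dfn}
A lamination $\Lambda$ has a \emph{crossing} if in some box there are $p,p',q\in\Lambda\cap\Q_3$ with $p'\in P(p)$ and $\Delta(p,q)<0<\Delta(p',q)$.
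\end{dfn}

A crossing is stable: if $P$ and $P'$ are plaques close to $P(p)$ and $P(q)$, then $\Delta(\cdot,P')$ takes on $P$ every value in a fixed interval around $0$.

\begin{lem}\label{order}
\begin{itemize}
\item[a)] If $w,w'\in\Q_2$ and $\Delta(w,w')<0$, there is $w''\in P(w')\cap\Q_3$ with $\Delta(w'',w)>0$. The same holds with both signs reversed.
\item[b)] For each $\rho>0$ there is $\varepsilon>0$ with the following property, for all diffeomorphisms $C^1$ close to $f$. If $w$ is $\varepsilon$-close to the midpoint of a central arc $\gamma$ of length $\rho$, then $W^{ss}(w)$ meets $W^{uu}_1(\gamma)$.
\end{itemize}
\end{lem}
\begin{proof}
a) The function $\Delta(w+te,w')$ is negative at $t=0$, and positive when $w+te$ has middle coordinate $5/2$. Take a zero $t>0$ in between and put $w''=S(w+te)\cap P(w')$. Then $\Delta(w'',w)=\Delta(w+te,w)=t$.

b) In a small box around the midpoint, $\Delta(w,\cdot)$ changes sign along $\gamma$.
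\end{proof}

A diffeomorphism has no trapping region if and only if it is chain transitive. Since $M$ is connected, any two points are then joined by $\delta$-pseudo orbits of every large length, for every $\delta>0$ \cite{RW}. Let $\mathcal T\subset\PH$ be the $C^r$ interior of the set of chain transitive diffeomorphisms.

\section{Generic properties}

Fix a smooth vector field $X$ with $\theta(X)\ge1$, and put $f_\tau=X_\tau\circ f$, where $X_\tau$ is its flow. The next lemma extends the one in \cite{SW}, with a different proof.

\begin{lem}[Connecting lemma]\label{connect}
Let $f\in\PH$ be chain transitive. Let $\phi^u(\xi,\tau)$ and $\phi^s(\zeta,\tau)$ be $C^1$ maps into $M$ defined near $(0,0)$. Suppose that at $(0,0)$ the derivatives $\partial_\xi\phi^u$ and $\partial_\zeta\phi^s$ are isomorphisms onto $E^u$ and $E^s$, and that
\[
\theta(\partial_\tau\phi^u)\ge0\ge\theta(\partial_\tau\phi^s).
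\]
Then for each $k\ge1$ there are arbitrarily small $(\xi,\zeta,\tau)$ and positive multiples $N$ of $k$ with $f_\tau^N(\phi^u(\xi,\tau))=\phi^s(\zeta,\tau)$.
\end{lem}
\begin{proof}
Take a $\delta$-pseudo orbit $x_0,\dots,x_N$ from $\phi^u(0,0)$ to $\phi^s(0,0)$ with $k\mid N$. Choose vector fields $Y_n$ of $C^1$ norm at most $C\delta$ whose time one maps send $f(x_n)$ to $x_{n+1}$. For $t\in[0,1]$ put $G_n=Y_{n,t}\circ f_\tau$, and consider the equation
\begin{equation}\label{bvp}
G_{N-1}\circ\dots\circ G_0(\phi^u(\xi,\tau))=\phi^s(\zeta,\tau).
\end{equation}
The unknown $w=(\xi,\zeta,\tau)$ has $\dim M$ coordinates, and $w=0$ is a solution for $t=1$.

We claim that there are $\varepsilon,C>0$, independent of $N$, such that at any solution with $|w|,\delta\le\varepsilon$, every solution $(\dot w,\dot t)$ of the linearized equation satisfies
\begin{equation}\label{apriori}
|\dot w|\le C\delta|\dot t|.
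\end{equation}
This implies the lemma. Taking $\dot t=0$ shows that the derivative in $w$ is invertible. So for $C\delta<\varepsilon$ the solution continues from $t=1$ to $t=0$, with $|w|\le C\delta$.

To prove the claim, fix a small $\eta>0$; the constants $C$ do not depend on it. Complete the sequence $G_n$ by $f$ in both directions. For small $\varepsilon$, the cone criterion gives an invariant partially hyperbolic splitting along the orbit of the solution. It is $\eta$-close to the splitting of $f$, and its central orientation is preserved. We take components, and $\theta$, in this splitting.

The variation $v_n$ of the orbit satisfies
\[
v_{n+1}=DG_nv_n+\dot\tau X_n+O(\delta|\dot t|),
\]
where $X_n$ is bounded and $\theta(X_n)\ge1/2$. We may suppose $\dot\tau\ge0$. Put $m=\dot\tau+\delta|\dot t|$. Contraction and expansion give
\[
\|v_N^s\|\le C(\|v_0^s\|+m),\qquad \|v_0^u\|\le C(\|v_N^u\|+m).
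\]
The boundary conditions give
\[
|\dot\xi|\le C(\|v_0^u\|+m),\qquad \|v_0^s\|\le C(\eta|\dot\xi|+m),
\]
and the symmetric bounds for $\dot\zeta$, $v_N^s$, $v_N^u$. Hence $|\dot\xi|+|\dot\zeta|\le Cm$ if $\eta$ is small. The sign hypothesis then yields $\theta(v_0)\ge-C\eta m$ and $\theta(v_N)\le C\eta m$.

Let $b_n>0$ be the central multiplier from time $n$ to time $N$, and let $\Sigma=b_1+\dots+b_N$. Then $\Sigma\ge1$ and $b_0\le C\Sigma$. The central component of the recurrence gives
\[
C\eta m\ge\theta(v_N)\ge b_0\theta(v_0)+\Sigma\,(\dot\tau/2-C\delta|\dot t|).
\]
Dividing by $\Sigma$ we get $\dot\tau\le C\delta|\dot t|+C\eta m$. For small $\eta$ this proves \eqref{apriori}.
\end{proof}

The lemma applies to discs which do not depend on $\tau$. It also applies to $W^u_{loc}(p_\tau)$ for a contracting point $p$, and to $W^s_{loc}(q_\tau)$ for an expanding point $q$. Indeed, differentiating the periodic point equation gives $\theta(\partial_\tau p_\tau)>0>\theta(\partial_\tau q_\tau)$.

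\begin{pro}\label{gen}
There is a residual set $\mathcal R_0\subset\mathcal T$ such that every $f\in\mathcal R_0$ satisfies:
\begin{itemize}
\item[1)] $f$ has periodic points, and all of them are hyperbolic;
\item[2)] $W^s(p)$ and $W^u(p)$ are dense for every periodic point $p$.
\end{itemize}
\end{pro}
\begin{proof}
By \cite[Theorem A]{GS}, any non-wandering point can be made periodic by a $C^r$ small perturbation. With the Kupka--Smale theorem this gives 1).

Let $U,V$ belong to a countable basis of $M$. The condition $\bigcup_{n\ge1}f^{kn}(U)\cap V\ne\emptyset$ is open, and it is dense in $\mathcal T$ by Lemma \ref{connect}. The same holds for $W^u(p)\cap V\ne\emptyset$, on any open set where a contracting point $p$ persists. So generically all powers of $f$ are transitive, and $W^u(p)$ is dense for contracting $p$. By transitivity of the power which fixes $p$, any open set has iterates under that power containing unit $u$-discs arbitrarily close to $p$. These discs meet $W^s_{loc}(p)$, so $W^s(p)$ is dense. Expanding points are symmetric.
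\end{proof}

Fix a countable family of charts such that, for any $f\in\PH$ and $x\in M$, one of them is a box with $x\in\operatorname{int}\Q_1$.

\begin{dfn}
We say that $f$ has a \emph{flat contact} if in one of these boxes there are a non-periodic point $x_*\in\operatorname{int}\Q_1$ and points $x_n\to x_*$, $y_n\in S(x_n)$, with $0<R_n:=|x_n-y_n|\to0$, such that:
\begin{itemize}
\item $\Delta(\cdot,y_n)$ does not change sign on $P(x_n)\cap\Q_2$;
\item for each $K$, every point of $P(x_n)$ within $KR_n$ of $x_n$ is within $o(R_n)$ of a zero of $\Delta(\cdot,y_n)$ on $P(x_n)$.
\end{itemize}
\end{dfn}

\begin{lem}[Technical lemma]\label{tech}
A generic $f\in\PH$ has no flat contact.
\end{lem}

\begin{cor}\label{cross}
Suppose $f$ has no flat contact. If a lamination $\Lambda$ carries no ergodic measure with negative central exponent, then it has a crossing.
\end{cor}
\begin{proof}
Suppose it has none. The lamination carries an ergodic measure $\mu$ whose conditionals on strong unstable leaves are absolutely continuous \cite{PeS}. For an ergodic measure of a $C^2$ diffeomorphism, positive entropy is equivalent to non-atomic conditionals on the Pesin unstable manifolds, and also to non-atomic conditionals on the stable ones \cite{LY}. The stable manifolds of $\mu$ are the strong stable leaves. Hence almost every point is accumulated, in its strong stable leaf, by other points of $\Lambda$.

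We therefore find a box, a plaque $P\subset\Lambda$, a set $Z\subset P\cap\Q_1$ of positive outer volume in $P$, and points
\[
w(z)\in S(z)\cap\Lambda\cap\Q_{3/2}\qquad(z\in Z)
\]
whose distance to $P$ is bounded away from $0$. No function $\Delta(\cdot,w(z))$ changes sign on $P\cap\Q_3$. After reducing $Z$ they all have the same sign, say they are $\le0$.

For $w$ among these points put $Z(w)=\{z\in Z:\Delta(z,w)=0\}$. These sets are nested. Otherwise take $z_1\in Z(w)\setminus Z(w')$ and $z_2\in Z(w')\setminus Z(w)$. The points $w_1=S(z_1)\cap P(w)$ and $w_2=S(z_2)\cap P(w')$ lie in $\Lambda\cap\Q_2$, with $\Delta(w_1,w_2)<0$ and $\Delta(w_2,w_1)<0$. Lemma \ref{order} a) then gives a crossing.

So every finite subset of $Z$ lies in a single $Z(w)$. Passing to a limit, we get $w\in\Lambda$ with $P(w)\cap P=\emptyset$ and $\Delta(\cdot,w)=0$ on $\overline Z$. Replace $Z$ by $\overline Z$ and put $\chi(z)=S(z)\cap P(w)$.

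By bounded distortion of the unstable Jacobian, there are $m_n\to\infty$ and unit $u$-discs $D_n\subset f^{m_n}(P)$ in which the relative volume of $Z_n=f^{m_n}(Z)$ tends to $1$. We may assume that $D_n$ converges. A strong unstable leaf contains at most one periodic point, so the limit disc has a non-periodic interior point $x_*$. The maximal inequality gives $x_n\in Z_n\cap D_n$, with $x_n\to x_*$, such that the relative volume of $Z_n$ tends to $1$ uniformly in all small balls of $D_n$ centered at $x_n$.

Put $\chi_n=f^{m_n}\chi f^{-m_n}$ and $y_n=\chi_n(x_n)$, and take a box of our family around $x_*$. The map $\chi_n$ moves points along stable leaves by a positive distance tending uniformly to $0$. If $z\in Z_n$ is near $x_n$ in $D_n$, then $\chi f^{-m_n}(z)$ and $\chi f^{-m_n}(x_n)$ lie on one plaque, and their orbits stay close for $m_n$ steps. Hence $\chi_n(z)\in P(y_n)$, that is, $\Delta(z,y_n)=0$. Finally $x_n,y_n\in\Lambda$, so $\Delta(\cdot,y_n)$ does not change sign on $P(x_n)\cap\Q_2$. This is a flat contact.
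\end{proof}

From now on, $\mathcal R$ is the residual subset of $\mathcal T$ on which the conclusions of Proposition \ref{gen} hold and neither $f$ nor $f^{-1}$ has a flat contact.

\section{The central derivative along unstable leaves}

\subsection{Following a leaf along an orbit}
Write $E^{cs}=E^s\oplus E^c$. Let $v_0\in E^{cs}_p$ be small. Given $v_j\in E^{cs}_{f^jp}$, let $v_{j+1}\in E^{cs}_{f^{j+1}p}$ be the small vector such that $\exp v_{j+1}$ lies on the local unstable leaf of $f(\exp v_j)$. We say that we \emph{follow} the leaf of $\exp v_0$ along the orbit of $p$.

\begin{lem}\label{follow}
There are $c,C>0$ such that, if $\|v_0\|\sum_{j\le n}\beta_j(p)\le c$, then $v_j$ is defined for $j\le n$, with $\|v_j\|\le2\beta_j(p)\|v_0\|$ and
\[
\|v_j-Df^jv_0\|\le C\beta_j(p)\|v_0\|^2\sum_{i<j}\beta_i(p).
\]
Moreover $\xi=f^{-n}(\exp v_n)$ lies on the local unstable leaf of $\exp v_0$, and
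\[
\bigl|\log\beta_n(\xi)-\log\beta_n(p)\bigr|\le C\sum_{j\le n}\|v_j\|^\alpha .
\]
\end{lem}
\begin{proof}
The point $f(\exp v_j)$ is $O(\|v_j\|^2)$-close to $\exp(Dfv_j)\in\exp(E^{cs})$. By transversality we slide it by $O(\|v_j\|^2)$, and $v_{j+1}=Dfv_j+O(\|v_j\|^2)$. Since $\|Df|_{E^{cs}}\|=\beta$, the first two bounds follow by induction. The leaf distance from $f^j\xi$ to $\exp v_j$ is at most $C\sum_{i\ge j}\lambda^{i-j}\|v_i\|^2$, which gives the last one.
\end{proof}

\subsection{Property SH}
We say that $f$ \emph{has SH} if $\sup\{\beta_n(x):x\in D,\ n\ge0\}=\infty$ for every $u$-disc $D$. The proof of the next lemma shows that this is the property of \cite{PuS}.

\begin{lem}\label{SH}
\begin{itemize}
\item[a)] If $f$ has SH, then so does every $g$ which is $C^1$ close to $f$. Moreover there is $\rho>0$ such that, for such $g$, every non-empty open set $U$ and all large $n$, the set $g^n(U)$ contains $W^{uu}_1(\gamma)$ for some central arc $\gamma$ of length $\rho$.
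\item[b)] If a lamination carries no ergodic measure with negative central exponent, then it contains a $u$-disc on which $\inf_{x,n}\beta_n(x)>0$.
\end{itemize}
\end{lem}
\begin{proof}
a) By bounded distortion, the interior of each unit $u$-disc contains a disc which some $f^n$ maps onto a unit $u$-disc, and on which $\beta_n>2$. This condition is open in the disc and in $f$. By compactness it holds with $n\le N_0$ for all unit $u$-discs of all nearby $g$.

Nesting these discs, we find in every unit $u$-disc a point whose forward orbit splits into pieces of length at most $N_0$, each with central derivative larger than $2$. Take such a point in an iterate of $U$, and a short central arc through it inside that iterate. By uniform continuity the arc grows by a factor $3/2$ along each piece, until it has a size independent of $U$ and $g$. It never loses more than a fixed factor afterwards. Small $u$-discs through its points grow to unit size.

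b) Otherwise the same nesting, with $\beta_n<1/2$, gives an orbit in the lamination with negative central exponent. Some ergodic component of a limit of its empirical measures has negative central exponent.
\end{proof}

\subsection{Heterodimensional cycles give SH}

\begin{lem}\label{cycle}
Let $p$ be contracting and $q$ expanding, both fixed by $F=f^\pi$, with central multipliers $a<1<b$ for $F$. Suppose that:
\begin{itemize}
\item[i)] every $u$-disc meets the stable manifold of the orbit of $p$;
\item[ii)] $W^s(q)$ meets both components of $W^u_{loc}(q)\setminus W^{uu}_{loc}(q)$;
\item[iii)] there is $z\in W^u(p)\cap W^s(q)$, and $\log a/\log b$ is irrational.
\end{itemize}
Then $f$ has SH.
\end{lem}
\begin{proof}
Here $\beta_n$ and Lemma \ref{follow} refer to $F$. Let $D$ be a $u$-disc. By i), after iterating we may assume that $D$ has unit size and its center is very close to $p$. By H\"older continuity, $a^{-n}\beta_n(F^{-n}z)$ and $b^{-m}\beta_m(z)$ have positive limits; call the second limit $A$.

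For large $n$, follow $D$ along the orbit of $F^{-n}z$. We get vectors $v_j^{(n)}=O(a^j)$ for $j\le n$. Put $w_n=v_n^{(n)}\in E^{cs}_z$. Restarting Lemma \ref{follow} at time $J$ gives
\[
w_n=DF^{n-J}v_J^{(n)}+O(a^{n+J}).
\]
For fixed $J$ the vector $v_J^{(n)}$ converges as $n\to\infty$. By domination, $a^{-n}DF^{n-J}v_J^{(n)}$ converges to a central vector. Hence $a^{-n}w_n$ converges to a central vector $w$. Put $\kappa=\theta(w)$.

As long as $\|w_n\|b^m$ is below a small constant, we can follow for $m$ more steps. This gives
\[
w_{n,m}=DF^mw_n+O(\|w_n\|^2b^{2m}),
\]
and a point $\xi\in D$ with $F^{n+m}\xi=\exp w_{n,m}$ and $\beta_{n+m}(\xi)\asymp a^nb^m$. If $\kappa=0$, we choose $m=m(n)$ with $\|w_n\|b^m\to0$ and $a^nb^m\to\infty$, and we are done.

Suppose $\kappa\ne0$. On $W^u_{loc}(q)$ the limit $\ell=\lim_k b^k\theta(\exp_q^{-1}F^{-k}(\cdot))$ exists in $C^1$, because $F$ is $C^2$ and $b$ is the weakest expansion. It satisfies $\ell\circ F=b\ell$ and $D\ell(q)=\theta$, and its level sets are the local strong unstable leaves. By ii), choose $y\in W^s(q)\cap W^u_{loc}(q)$ such that $\ell(y)$ has the sign of $\kappa$.

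Fix a large $k$. By iii) there are $n,m\to\infty$ with $\kappa Aa^nb^m\to b^{-k}\ell(y)$. The points $\exp w_{n,m}$ accumulate on a point $y_k$ whose backward orbit stays near $q$. Thus $y_k\in W^u_{loc}(q)$, and $b^k\ell(y_k)\to\ell(y)$ as $k\to\infty$. Choose $y_k'\in W^u_{loc}(q)$ with $y_k'\to y$ and $\ell(y_k')=b^k\ell(y_k)$. Then $F^{-k}y_k'$ is on the local strong unstable leaf of $y_k$.

So $y_k'$ is a limit of iterates of points of $D$, reached with central derivative $\asymp a^nb^mb^k\asymp1$, uniformly in $k$. The same is then true of $y$. Since $\beta_j(y)\to\infty$, the central derivatives on $D$ are unbounded.
\end{proof}

\section{Proof of Theorems 1 and 2}

The following lemma is proved in \S6.

\begin{lem}[Main lemma]\label{main}
Let $f\in\mathcal R$. Either $f$ has SH, or $M$ is a minimal lamination and $f$ has a contracting periodic point.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t2}]
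Combine Lemma \ref{tech}, Corollary \ref{cross} and Lemma \ref{lam} c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Both alternatives are $C^1$ open. So it is enough to find a robustly mixing diffeomorphism in any non-empty open set $\mathcal V\subset\mathcal T$.

\smallskip\noindent{\bf Step 1.} {\it There is $f\in\mathcal R\cap\mathcal V$ such that $f$ or $f^{-1}$ has SH.}

Take $f\in\mathcal R\cap\mathcal V$ and suppose neither has SH. By the main lemma for $f$ and $f^{-1}$, there are a contracting point $p$ and an expanding point $q$, and $M$ is a minimal lamination. By Lemma \ref{lam} a) and compactness, each unit $u$-disc crosses $W^s_{loc}(p)$ after a bounded number of iterates. So condition i) of Lemma \ref{cycle} holds near $f$. Condition ii) holds because $W^s(q)$ is dense, and it persists by transversality.

Lemma \ref{connect} gives $g\in\mathcal V$ close to $f$ with a point $z\in W^u(p_g)\cap W^s(q_g)$. Take coordinates $(x_1,x_2)$ at $p_g$ in which $W^u_{loc}(p_g)=\{x_1=0\}$ and $E^{cs}$ is tangent to $\{x_2=0\}$ at $p_g$. Compose $g$ with $(x_1,x_2)\mapsto(\exp(t\psi)x_1,x_2)$, where $\psi$ is a bump function with small support, equal to $1$ near $p_g$. This leaves the orbits of $z$ and $q_g$ unchanged, and multiplies the central multiplier of $p_g$ by $\exp t$. For suitable small $t$, condition iii) holds.

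The new diffeomorphism has SH. By Lemma \ref{SH}, so do the elements of $\mathcal R$ near it.

\smallskip\noindent{\bf Step 2.} {\it Such an $f$ is robustly mixing.}

By symmetry suppose $f$ has SH. Let $q$ be any periodic point. Since $W^s(q)$ is dense, $W^s(q_g)$ is $\varepsilon$-dense for all $g$ which are $C^1$ close to $f$, with $\varepsilon$ as small as we like. It is also a union of strong stable leaves. By Lemmas \ref{SH} a) and \ref{order} b), it meets $g^n(U)$ for every non-empty open set $U$ and all large $n$. Hence $W^s(q_g)$ is dense.

If $f^{-1}$ has SH, then $W^u(q_g)$ is dense for the same reason. Otherwise we choose $q$ to be the expanding point given by the main lemma for $f^{-1}$. As in Step 1, every disc of a strong stable leaf of $g$ then has a backward iterate meeting $W^u_{loc}(q_g)$. In both cases the unstable manifold of the orbit of $q_g$ is dense.

Let $U,V$ be non-empty open sets. Then $V$ meets $W^u(q')$ for some $q'$ in the orbit of $q_g$, and $U$ meets the stable manifold of every point of this orbit. The inclination lemma gives $g^n(U)\cap V\ne\emptyset$ for all large $n$.
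\end{proof}

\section{Proof of the main lemma}

Suppose $f$ does not have SH. Take a $u$-disc $D$ on which the $\beta_n$ are uniformly bounded above, and let $\Lambda$ be the minimal lamination given by Lemma \ref{lam} a). We divide the proof into two cases.

\medskip\noindent{\bf Case A:} {\it $\Lambda$ carries an ergodic measure with negative central exponent.}

By Lemma \ref{lam} c), $\Lambda$ contains a contracting periodic point $p$. So it contains $W^{uu}(p)=W^u(p)$, which is dense. Thus $\Lambda=M$, and the lemma holds.

\medskip\noindent{\bf Case B:} {\it $\Lambda$ carries no such measure.}

By Corollary \ref{cross}, $\Lambda$ has a crossing. We show that this case is impossible.

\medskip\noindent{\bf Claim 1.} {\it $\beta_n(x)\asymp1$ uniformly for $x\in\Lambda$ and $n\ge0$.}

\begin{proof}
Lemma \ref{SH} b) gives a $u$-disc $D'\subset\Lambda$ on which the $\beta_n$ are uniformly bounded below. Forward iterates of $D$ and of $D'$ approximate the two plaques of the crossing. Replacing the discs by such iterates, we get interior points $z\in D$ and $z'\in D'$ on one strong stable leaf. Then $\beta_n(z)\asymp\beta_n(z')$, so both are $\asymp1$.

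By bounded distortion there is $B$ such that, for all large $n$ and all $j$, we have $\beta_j\le B$ on $W^{uu}_1(f^nz)$ and $\beta_j\ge B^{-1}$ on $W^{uu}_1(f^nz')$. Along a subsequence these discs converge to the same $u$-disc of $\Lambda$, on which both bounds hold. Its forward iterates are dense in $\Lambda$. Hence $B^{-2}\le\beta_j\le B^2$ on $\Lambda$.
\end{proof}

\noindent{\bf Claim 2.} {\it $\Lambda$ contains a non-trivial central arc.}

\begin{proof}
Let $\delta>0$ be small and $N=\lceil\log^2\delta\rceil$. Then $\lambda^{N/2}=o(\delta)$ and $N^3\delta=o(1)$ as $\delta\to0$. All constants below are independent of $\delta$.

{\it Links.} A \emph{seed} is a pair $(x,v)$ with $x\in\Lambda$, $v\in E^{cs}_x$, $\exp v\in\Lambda$ and
\[
\delta/C_0\le\theta(v)\le\|v\|\le C_0\delta .
\]
The constant $C_0$ is fixed in the doubling step below. Take any $\hat x\in W^{uu}(x)$ within leaf distance $\lambda^{N/2}$ of $x$, and follow the local leaf of $\exp v$ along the orbit of $\hat x$. For $N\le n\le N^3$, we call the resulting pair $(f^n\hat x,\exp\hat v_n)$ a \emph{link of age $n$}. The initial vector is $v+o(\delta)$. By Claim 1 and Lemma \ref{follow},
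\begin{equation}\label{link}
\theta(\hat v_n)\asymp\delta,\qquad \|\hat v_n^s\|=o(\delta).
\end{equation}

A link can be slid along its leaves. Moving its first point by a bounded leaf distance at age $n$ moves $\hat x$ by $O(\lambda^n)$, and the second point moves continuously in its own leaf. If we slide by a bounded distance at each age $n\ge N$, then $\hat x$ moves by $O(\lambda^N)$ in total. So we still have a link from the same seed, and \eqref{link} holds with the same constants.

{\it Chains.} A \emph{chain} is a sequence of local unstable leaves $P_0,\dots,P_k$ of $\Lambda$ in which consecutive leaves are joined by a link. We require $k\delta\le c_1$, for a small constant $c_1$. By sliding, the links can be placed end to end. By \eqref{link} they form a polygon of length $\asymp k\delta$, almost tangent to the positive direction of $E^c$. Thus the leaves of a chain are as close to each other as we wish, if $c_1$ is small.

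It follows that a chain can be carried along the orbit of any point of any of its leaves. After each iteration we cut the images back to local leaves near the new point, and slide the links there. Only the ages change.

{\it Doubling.} By minimality and compactness there is $T$ such that any local leaf of $\Lambda$ can be brought, in at most $T$ iterations, very close to either plaque of the crossing. Take two copies $(P_i)$ and $(P_i')$ of a chain, and carry them in this way near the first and the second plaque respectively. Since $c_1$ is small, stability of the crossing gives $\xi\in P_k$ with $\Delta(\xi,P_0')=-\delta$. So there is $A\in S(\xi)$ with $A+\delta e\in P_0'$.

The vector of $E^{cs}_A$ which leads to $P_0'$ has norm $\asymp\delta$ and central coordinate $\asymp\delta$. Also $\beta_n(A)\asymp\beta_n(\xi)\asymp1$. Follow $P_0'$ along the orbit of $A$ for $N$ steps. The resulting vector satisfies the bounds \eqref{link}, and $f^NA$ is $o(\delta)$-close to $f^N\xi$. So we obtain a seed based at $f^N\xi$, with a constant $C_0$ depending only on $f$, $\Lambda$ and the crossing.

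Carry the two copies along the orbits of $\xi$ and $A$ during these $N$ steps. After $N$ more steps the seed has become a link from the last leaf of the first copy to the first leaf of the second. We have a chain with $2k+1$ links, and the ages have grown by at most $T+2N$.

Start with $k=0$ and double as long as the condition $k\delta\le c_1$ allows. This takes at most $\log_2(1/\delta)$ rounds, so all ages stay below $N^3$. The final chain has $k\delta\ge c_1/3$. As $\delta\to0$, a subsequence of its polygons converges to a central arc of positive length. The vertices lie in $\Lambda$ and the sides tend to $0$, so this arc lies in $\Lambda$.
\end{proof}

Let $p$ be a periodic point. Its stable manifold is dense. By Claim 2 and Lemma \ref{order} b) it meets $\Lambda$, so $p\in\Lambda$. But $p$ is hyperbolic, which contradicts Claim 1. This proves the main lemma. \qed

\section{Proof of the technical lemma}

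For a generic $f$, a flat contact persists in a weak sense under all small perturbations. We push one plaque independently at $K$ places, and select a contact for each value of the $K$ parameters. The selection need not be continuous. But for large $K$ there are more parameters than itineraries, so two selected contacts have almost the same past. Comparing them will show that one of them changes sign.

\subsection{A generic property}
Consider a chart of our countable family, a sign, and closed balls $B,B',B_1,\dots,B_K\subset\Q_1$ with rational centers and radii. Among the $g\in\PH$ for which the chart is a box, let $\mathcal C$ be the set of those with the following property. There are $x\in B$ and $y\in B'$ such that $\Delta_g(\cdot,y)$ has the given sign, in the weak sense, on $P_g(x)\cap\Q_2$, and has a zero in each $P_g(x)\cap B_j$.

The set $\mathcal C$ is relatively closed, and there are countably many such sets. So we have:

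\begin{lem}\label{baire}
A generic $f\in\PH$ lies in the interior of every set $\mathcal C$ which contains it.
\end{lem}

\subsection{Comparing the orbits of two maps}
Fix $f$ and a box. Embed $M$ in some $\mathbb R^m$ so that the box, with its coordinates, is a piece of an affine subspace. Extend each diffeomorphism to a tubular neighborhood by composing it with the normal projection. At $p\in M$ we have $\mathbb R^m=(T_pM)^\perp\oplus E^s\oplus E^c\oplus E^u$. We let $\|v\|$ be the largest length of the four components, and $|v|$ the Euclidean length.

Let $F$ be $f$ or $f^{-1}$. For $F=f$ put $E^-=(TM)^\perp\oplus E^s$ and $E^+=E^u$; for $F=f^{-1}$ exchange $s$ and $u$. Fix a large constant $L$, depending only on $f$ and the embedding, which bounds the $C^2$ norms near $f^{\pm1}$ and the ratios of the two norms. Put
\[
\kappa=(\lambda^{-1}-1)/3,\qquad C_1=L^2(1+2/\kappa),
\]
and choose $\nu\in(\lambda,1)$ with $\nu(1+2\kappa)\ge1$.

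Let $\rho>0$ be small, $0<\delta\le\rho^2$, and let $N$ satisfy $\nu^N\le\delta$. Consider diffeomorphisms $G_n,\tilde G_n$ which are $\rho$-close to $F$ in $C^2$, with $|\tilde G_n-G_n|\le L\delta$. Put $\Gamma_n=\sup\|D\tilde G_n-DG_n\|$. Take orbits $p_{n+1}=G_n(p_n)$ and $\tilde p_{n+1}=\tilde G_n(\tilde p_n)$ in $M$, and put $v_n=\tilde p_n-p_n$. Components and norms at time $n$ are taken at $p_n$. Write
\[
b_n=\|DF|_{E^c_{p_n}}\|,\qquad b_n^-=\lambda\min\{1,b_n\},\qquad b_n^+=\max\{1,b_n\}.
\]
Notice that $b_n^-b_n^+=\lambda b_n$.

Given $\omega>0$, if $\rho$ is small then by \eqref{adapted} any average $A$ of derivatives of $G_n$ or $\tilde G_n$ at points $3\rho$-close to $p_n$ satisfies
\begin{equation}\label{lin}
\begin{gathered}
\|(Av)^-\|\le b_n^-\|v^-\|+\omega\|v\|,\qquad
\bigl|\|(Av)^c\|-b_n\|v^c\|\bigr|\le\omega\|v\|,\\
\|(Av)^+\|\ge\lambda^{-1}b_n^+\|v^+\|-\omega\|v\|.
\end{gathered}
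\end{equation}
We always take $\omega\le\kappa/2$.

Call the time $n$ \emph{escaping} if $\|v_n^+\|=\|v_n\|>C_1\delta$. When $|v_n|\le\rho$, the vector $v_{n+1}$ differs from some $Av_n$ by at most $L^2\delta$ in norm. So \eqref{lin} gives, in that case:
\begin{itemize}
\item[E1] If $n$ is escaping, then so is $n+1$, and $\|v_{n+1}\|\ge(1+2\kappa)\|v_n\|$.
\item[E2] If $n+1$ is not escaping, then $\|v_{n+1}\|\le(b_n^++\omega)\|v_n\|+C_1\delta$.
\end{itemize}
The two orbits are \emph{matched} if there is $n_*\le N$ such that $|v_n|\le\rho$ for $n\le n_*$, no time $n\le n_*$ is escaping, and either $n_*=N$ or $|v_{n_*}|\ge\rho^2$.

\begin{lem}\label{match}
\begin{itemize}
\item[a)] If $|v_n|\le\rho$ for all $n\le2N$, the orbits are matched.
\item[b)] Let $F=f$, $G_n=g$, $\tilde G_n=\tilde g$, and let $w\in M$ be $\rho^3$-close to $p_0$. There is $\tilde p_0\in W^{uu}_{\tilde g}(w)$, at leaf distance $O(|w-p_0|+\delta)$ from $w$, whose orbit is matched with that of $p_0$.
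\end{itemize}
\end{lem}
\begin{proof}
a) By E1, an escaping time $n\le N$ would give $\|v_{2N}\|\ge\nu^{-N}C_1\delta\ge1$.

b) Slide $w$ along its local unstable leaf to the point $w_0$ with $(w_0-p_0)^+=0$. Inductively, slide $\tilde g(w_n)$ to the point $w_{n+1}$ with $(w_{n+1}-p_{n+1})^+=0$. Stop at the first time $n_*$ such that $n_*=N$ or $|w_{n_*}-p_{n_*}|\ge\rho^2$. All slides are $O(\rho^2)$.

Put $\tilde p_n=\tilde g^{\,n-n_*}(w_{n_*})$. Backward contraction of the leaves gives $|v_n|=O(\rho^2)$ for $n\le n_*$, so $|v_n|\le\rho$. The time $n_*$ is not escaping, so by E1 no earlier time is. Finally $\tilde p_0-w$ is almost parallel to $E^u$. If it were much longer than $|w-p_0|+\delta$, the time $0$ would be escaping.
\end{proof}

The next estimate is the reason why no bunching condition is needed.

\begin{lem}\label{second}
For each $\eta\in(0,1)$ and every small enough $\rho$, there is $C_2$ with the following property. Let $(p_n),(\tilde p_n)$ be matched, and let $(q_n),(\tilde q_n)$ be two more orbits of $(G_n),(\tilde G_n)$. Put $d_n=q_n-p_n$ and $\tilde d_n=\tilde q_n-\tilde p_n$. Suppose that for $n\le n_*$ these vectors have length at most $\rho$, with $\|d_n\|=\|d_n^-\|$ and $\|\tilde d_n\|=\|\tilde d_n^-\|$. Then $D_0=\tilde d_0-d_0$ satisfies
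\[
\max\{\|D_0^c\|,\|D_0^+\|\}\le\eta\|D_0\|+C_2\sigma\Bigl(\|v_0\|+\delta+\sum_n\nu^n\Gamma_n\Bigr),
\]
where $\sigma=\max\{\|d_0\|,\|\tilde d_0\|\}$.
\end{lem}
\begin{proof}
Choose $\omega$, and then $\rho$, so that for all possible values of $b_n$,
\[
(b_n^-+\omega)(b_n^++\omega)\le\nu(b_n-2\omega),\qquad
\eta\lambda b_n+2\omega\le\eta(b_n-2\omega).
\]
Put $\Pi_n=\prod_{i<n}(b_i-2\omega)$ and $M_n=\prod_{i<n}(b_i^++\omega)\ge1$. By \eqref{lin} and E2, for $n\le n_*$,
\begin{equation}\label{growth}
\|d_n\|,\ \|\tilde d_n\|\le\sigma\nu^n\Pi_n/M_n,\qquad
\|v_n\|\le(\|v_0\|+nC_1\delta)M_n .
\end{equation}

Let $D_n=\tilde d_n-d_n$. Dropping the index $n$ on the right, we have
\begin{align*}
D_{n+1}={}&[\tilde G(\tilde p+\tilde d)-\tilde G(\tilde p+d)]\\
&+[\tilde G(\tilde p+d)-\tilde G(\tilde p)-\tilde G(p+d)+\tilde G(p)]\\
&+[(\tilde G-G)(p+d)-(\tilde G-G)(p)].
\end{align*}
The first bracket is $AD_n$, with $A$ as in \eqref{lin}. The sum of the other two has norm at most $\epsilon_n=C(\|v_n\|+\Gamma_n)\|d_n\|$.

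Put $\Psi(D)=\max\{\|D^c\|,\|D^+\|\}-\eta\|D^-\|$. By \eqref{lin} and the choice of $\omega$, we have $\Psi(AD)\ge(b_n-2\omega)\Psi(D)$. Hence $\Psi(D_{n+1})\ge(b_n-2\omega)\Psi(D_n)-2\epsilon_n$, and therefore
\[
\Psi(D_0)\le\frac{\|d_{n_*}\|+\|\tilde d_{n_*}\|}{\Pi_{n_*}}+2\sum_{n<n_*}\frac{\epsilon_n}{\Pi_{n+1}} .
\]
By \eqref{growth}, the sum is at most $C\sigma\sum_n\nu^n(\|v_0\|+nC_1\delta+\Gamma_n)$. The first term is at most $2\sigma\nu^{n_*}/M_{n_*}$. If $n_*=N$, this is at most $2\sigma\delta$. Otherwise $|v_{n_*}|\ge\rho^2$, and \eqref{growth} gives
\[
1/M_{n_*}\le L\rho^{-2}(\|v_0\|+n_*C_1\delta).
\]
Since $n\nu^n$ is bounded, the estimate follows in both cases.
\end{proof}

\subsection{Proof of Lemma \ref{tech}}
Let $f$ satisfy Lemma \ref{baire}, and suppose it has a flat contact at $x_*$. Passing to a subsequence we may fix the sign, say $\Delta(\cdot,y_n)\ge0$; the other sign is symmetric. Use the box of the contact in \S7.2, and rescale the vector $e$ so that $\theta_{x_*}(e)=1$.

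\medskip\noindent{\bf The constants.} They are chosen in the following order.
\begin{itemize}
\item[1)] $\eta$ is small in terms of $L$ and $C_1$ only, as required at the end of the proof. Then $\rho$ and $C_2$ are given by Lemma \ref{second}.
\item[2)] $M$ is partitioned into $J$ cells of diameter less than $\rho$, and $K$ is an integer with
\[
K>K_0:=4m+4\log J/|\log\nu|.
\]
\item[3)] $T$ is large. Then $O$ is a small ball around $x_*$ with $f^i(\overline O)\cap\overline O=\emptyset$ for $0<|i|\le T$. On $O$ the projections and norms are $\eta$-close to those at $x_*$.
\item[4)] $(\bar x,\bar y)=(x_n,y_n)$ and $R=R_n$, for a very large $n$.
\end{itemize}

\noindent{\bf The perturbation.} By the definition of a flat contact, $\Delta(\cdot,\bar y)$ has zeros $z_1,\dots,z_K\in P(\bar x)$ with $\bigl||z_j-\bar x|-jR\bigr|<R/4$. At scale $R$, the plaques $P(\bar x)$ and $P(\bar y)$ are almost parallel affine planes at distance at least $R/2$. So the closed balls of radius $R/10$ around the $z_j$ are disjoint, and they miss $\bar x$ and $P(\bar y)$.

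Let $\psi_j$ be a bump function supported in the $j$-th ball, with $0\le\psi_j\le1$, equal to $1$ on the ball of half the radius, and with derivative $O(1/R)$. For $t\in[0,t_0]^K$, let $h_t$ be the time one map of $\sum_jt_j\psi_je$, and put $g_t=h_t\circ f$. We take $t_0$ very small, after all the other choices. For two parameters $t,\tilde t$ with $\delta=\max_j|t_j-\tilde t_j|$,
\[
|g_{\tilde t}^{\pm1}-g_t^{\pm1}|\le L\delta,\qquad
\|Dg_{\tilde t}^{\pm1}-Dg_t^{\pm1}\|\le C\delta/R .
\]
The supports are disjoint, so $L$ does not depend on $K$. The constant $C$ does not depend on $T$ or $R$.

Choose rational balls $B,B',B_j$ around $\bar x,\bar y,z_j$, of radius much smaller than $R$. By Lemma \ref{baire}, for small $t_0$ all $g_t$ belong to the corresponding set $\mathcal C$. For each $t$ choose points $x_t\in B$ and $y_t\in B'$ as in its definition.

\medskip\noindent{\bf Counting.} Let $\varepsilon$ be very small and $N=\lceil\log\varepsilon/\log\nu\rceil$. Label each $t\in\varepsilon\mathbb Z^K\cap[0,t_0]^K$ by the following data:
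\begin{itemize}
\item the cells containing $x_t$ and $y_t$ in a cubical grid of $\mathbb R^m$ of diameter $\varepsilon^2$;
\item the cells of our partition containing $g_t^{-n}x_t$ and $g_t^{-n}y_t$, for $0\le n\le2N$.
\end{itemize}
There are $O(\varepsilon^{-4m}J^{4N+2})=O(\varepsilon^{-K_0})$ labels, and at least $(t_0/\varepsilon)^K$ parameters. So two distinct parameters $t,\tilde t$ have the same label. Their distance $\delta$ is at least $\varepsilon\ge\nu^N$. We name them so that $\tilde t_j-t_j=-\delta$ for some $j$.

Write $g,x,y$ for the objects at $t$, and use tildes for those at $\tilde t$. By Lemma \ref{match} a), the backward orbits of $x$ and $\tilde x$ are matched, and so are those of $y$ and $\tilde y$. Also $\|\tilde x-x\|,\|\tilde y-y\|\le\eta\delta$.

\medskip\noindent{\bf Comparing the two contacts.} Take $x'\in P_g(x)\cap B_j$ with $\Delta_g(x',y)=0$, and let $y'=S_g(x')\cap P_g(y)$. The plaque $P_{\tilde g}(\tilde x)$ passes very close to $x'$. By Lemma \ref{match} b), it contains a point $\tilde x'$ very close to $x'$ whose forward orbit is matched with that of $x'$. Both points lie well inside the region where $\psi_j=1$.

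Since $\Delta_{\tilde g}(\tilde x',\tilde y)\ge0$, there are $\hat y\in S_{\tilde g}(\tilde x')$ and $\tilde y'\in P_{\tilde g}(\tilde y)$ with
\[
\hat y-\tilde y'=se,\qquad s\ge0 .
\]
Put
\[
V=\tilde x'-x',\quad W=\tilde y'-y',\quad \hat W=W+se,\quad
Z=\max\{\delta,\|V\|,\|W\|,\|\hat W\|\}.
\]
All these points lie in $O$, within $O(KR)$ of $\bar x$, so the vectors have no normal component. From now on components are taken at $x_*$. The symbol $\approx$ means equality up to $C_3\eta Z$, where $C_3$ depends only on $L$ and $C_1$.

We apply Lemma \ref{second} three times, with initial points $(p_0,q_0;\tilde p_0,\tilde q_0)$ as follows:
\[
\begin{array}{ll}
F=f^{-1}:&(y,\ y';\ \tilde y,\ \tilde y'),\\[2pt]
F=f^{-1}:&(x,\ x'-t_je;\ \tilde x,\ \tilde x'-\tilde t_je),\\[2pt]
F=f:&(x',\ y';\ \tilde x',\ \hat y).
\end{array}
\]
Each time we take $G_n=\tilde G_n=F$ for $n<T$, and $G_n=g^{\pm1}$, $\tilde G_n=\tilde g^{\pm1}$ for $n\ge T$. Notice that $x'-t_je=h_t^{-1}(x')$, and that $h_t$ fixes $x,y,y'$; the same holds with tildes. By the choice of $O$, the resulting sequences are, for $n\ge1$, the true $g$- and $\tilde g$-orbits of the points considered.

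The vectors $d_n,\tilde d_n$ are then short secants of strong leaves which $F$ contracts; for $n=0$ this holds up to an error $O(t_0)$. So the hypotheses of Lemma \ref{second} hold. We have $\sigma=O(KR)$ and $\sum_n\nu^n\Gamma_n=O(\nu^T\delta/R)$. Hence the last term in its conclusion is
\[
O\bigl(C_2K(R+\nu^T)Z\bigr),
\]
which is less than $\eta Z$ by choices 3) and 4). The three applications give
\begin{equation}\label{three}
W^c,\,W^s\approx0,\qquad (V+\delta e)^c,\,(V+\delta e)^s\approx0,\qquad
(\hat W-V)^c,\,(\hat W-V)^u\approx0 .
\end{equation}

Taking central coordinates,
\[
s+\delta=\theta(\hat W-V)+\theta(V+\delta e)-\theta(W)\approx0 .
\]
Both terms on the left are non-negative, so $s\approx0$ and $\delta\approx0$. Then \eqref{three} gives
\[
V^c,\,V^s\approx0,\qquad \hat W\approx W,\qquad W^u\approx V^u .
\]
The time $0$ is not escaping for the forward orbits of $x'$ and $\tilde x'$. So, up to an error $\approx0$,
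\[
\|V^u\|\le\max\{\|V^s\|,\|V^c\|,C_1\delta\},
\]
and $V^u\approx0$ as well. Altogether $Z\le C_3\eta Z$. Since $Z\ge\delta>0$, this is impossible if in 1) we take $\eta<1/C_3$. The technical lemma is proved. \qed

\end{document}
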